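\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\js}[2]{\bigl(\tfrac{#1}{#2}\bigr)}
\newcommand{\sumf}{\sideset{}{^\flat}\sum}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\se}{\mathsf e}
\newcommand{\EE}{\mathbb E}
\newcommand{\ve}{\varepsilon}

\title{The order of magnitude of bilinear sums of Jacobi symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cB(M,N)$ be the largest modulus of $\sum a_mb_n\js nm$, where $m\le M$ and $n\le N$ are odd and the coefficients are bounded by~$1$. We determine its order of magnitude for all $M$ and $N$. In particular $\cB(N,N)\asymp N^{3/2}(\log N\log\log N)^{1/2}$, which answers a question of Jiang, Lau and Tang in the negative. We embed the Jacobi symbol in a family of operators that nearly satisfy the anticommutation relations of fermions. This gives both a weighted form of the quadratic large sieve and vectors that are extremal for it.
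\end{abstract}

\section{Introduction and results}

\subsubsection*{Main result}
For $M,N\ge2$ we consider
\[
\cB(M,N)=\sup_{|a_m|,|b_n|\le1}\Bigl|\sum_{\substack{m\le M,\ n\le N\\ 2\nmid mn}}a_mb_n\Bigl(\frac nm\Bigr)\Bigr|.
\]
Quadratic reciprocity gives $\cB(M,N)\asymp\cB(N,M)$. We therefore assume $M\ge N$ and put
\[
R=\frac{1+\log M}{1+\log(M/N)}.
\]

\begin{thm}\label{main}
For $M\ge N\ge2$ we have
\[
\cB(M,N)\asymp M\sqrt{N\log N}\,\sqrt{1+\log R}.
\]
In particular $\cB(N,N)\asymp N^{3/2}\sqrt{\log N\log\log N}$ for $N\ge3$.
\end{thm}

Y.~Jiang, Y.-K.~Lau \& Z.~Tang proved in \cite[Corollary 1.5]{JLT} that
\begin{equation}\label{known}
M\sqrt{N\log N}\ll\cB(M,N)\ll M\sqrt N\log N .
\end{equation}
In \cite[Remark 1.6]{JLT} they announce the upper bound $M\sqrt{N\log N}\,(1+\log R)$, and they ask whether the last factor can be removed. By Theorem~\ref{main}, it can be replaced by its square root and by nothing smaller.

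The argument has four steps.

\subsubsection*{First step: an exchange relation}
We realize the Jacobi symbol on odd squarefree integers as a corner of a larger matrix $[x,y]$, indexed by objects that have a size $|x|$. To a function $f$ we attach the operator $\psi(f)$ whose entries are proportional to $[x,y]\,|x|^{-1/2}f(\log(|x|/|y|))$. Theorem~\ref{exchange} says that a suitable average of $\psi(f)^*\psi(g)+\psi(g)\psi(f)^*$ is exactly a scalar.

\subsubsection*{Second step: a weighted large sieve}
Iterating this relation gives the following inequality.

\begin{thm}\label{weighted}
For $X\ge1$ and any complex numbers $v(m)$, we have
\[
\sumf_{n\le X}\log\frac{2X}{n}\,\Bigl|\sumf_{m\sim X}v(m)\Bigl(\frac nm\Bigr)\Bigr|^2\ll X\log(2X)\sumf_{m\sim X}|v(m)|^2 .
\]
\end{thm}

\subsubsection*{Third step: extremal vectors with bounded entries}
Products of $k$ operators $\psi(f)$ show that each scale $\log(X/n)\asymp(\log X)/k$ can saturate Theorem~\ref{weighted} on its own. Two random twists then make the entries of the extremal vectors bounded.

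\begin{thm}\label{flat}
There is a constant $c>0$ with the following property. Let $M$ be large, let $2\le k\le(\log M)^{1/100}$ be an integer, and put $L=c(\log M)/(16k)$. Then there are vectors $A(m)$ and $B(n)$ in a Hilbert space, with $\|A(m)\|\le\phi(m)/m$ and $\|B(n)\|\le1$, such that
\[
\Re\sumf_{m\le M}\ \sumf_{Me^{-3L}\le n\le Me^{-L/2}}\frac{\langle B(n),A(m)\rangle}{\sqrt n}\Bigl(\frac nm\Bigr)\gg M\sqrt{\log M}.
\]
\end{thm}

\subsubsection*{Fourth step: adding up the scales}
When integers are grouped according to their squarefree part, every dyadic range of squarefree parts receives the same $\ell^2$-weight. About $\log R$ dyadic scales of $\log(M/n)$ are in play. Cauchy's inequality in one direction, and Grothendieck's inequality in the other, turn their number into the factor $\sqrt{1+\log R}$.

\subsection*{Notation}
The sign $\flat$ restricts a sum to odd squarefree positive integers, and $m\sim X$ means $X/2<m\le X$. The letter $p$ denotes an odd prime and $\phi$ is Euler's function. We put $f^r(\lambda)=f(\lambda-r)$, $\zeta_2(s)=(1-2^{-s})\zeta(s)$ and $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$. Error terms in operator identities are measured in operator norm. Bounds for operators on $\ell^2$ are applied without comment to sequences with values in a Hilbert space.

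\section{Related works}

\subsubsection*{The quadratic large sieve}
D.R.~Heath-Brown \cite{HB} proved that the matrix $\js nm$, on odd squarefree $m\le M$ and $n\le N$, has squared norm $\ll_\ve(MN)^\ve(M+N)$. Z.~Liu \cite{Liu} made the dependence on $\ve$ explicit. Jiang, Lau \& Tang \cite{JLT} removed the factor $(MN)^\ve$ on dyadic ranges, by means of a weight for which the dual sum is non-negative and cancels the off-diagonal terms exactly. Our Theorem~\ref{exchange} extends their identity, and the weight of Lemma~\ref{weight} is theirs up to Euler factors and a Gaussian.

They also announce, in \cite[Remark 1.4]{JLT}, that the squared norm on initial intervals has order $M\min(\sqrt{\log M},R)$. We do not use this result. Applying it to each scale separately would give Theorem~\ref{weighted} with an extra factor $\log\log X$. From \cite{JLT} we quote only the lower bound in \eqref{known}, and only for bounded $R$.

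\subsubsection*{Correction factors and vertex operators}
Altering the Jacobi symbol at square factors in order to restore a functional equation is the basic device in the theory of Weyl group multiple Dirichlet series; see G.~Chinta \& P.~Gunnells \cite{CG}. We need corrections that are also inner products, and we obtain them from the vertex operators of M.~Jimbo \& T.~Miwa \cite{JM}. A link between metaplectic Whittaker functions and quantum affine algebras was found by B.~Brubaker, V.~Buciumas, D.~Bump \& H.~Gustafsson \cite{BBBG}. The reading of functional equations as exchange relations appears in the work of M.~Kapranov \cite{Kap}.

\part{An exchange relation}

\section{The local pairing}

Put
\[
\nu_p(y)=\prod_{j\ge0}\frac{1-y^2p^{-2j}}{1-y^2p^{-2j-1}},\qquad \nu_p^\circ(y)=\frac{\nu_p(y)}{1-y^2},\qquad c_p=\nu_p^\circ(1)=\frac{\nu_p(1/p)}{1-1/p}.
\]
The coefficient of $y^{2j}$ in $\nu_p^\circ$ is $O(p^{-j})$, and $c_p\asymp1$.

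\begin{lem}\label{local}
There is a graded Euclidean space $V=\bigoplus_{d\ge0}V_d$, with $\dim V_d\le2^d$ and $\dim V_0=\dim V_1=1$, and there are maps $H_{de}:V_e\to V_d$, with $H_{de}^*=H_{ed}$ and $H_{00}=1$, that have the following property. For $u\in V_a$ and $u'\in V_b$, the series
\[
K(u,u';y)=\sum_{d\ge0}\langle H_{da}u,H_{db}u'\rangle y^d
\]
equals $\nu_p(y)P(y)/(1-y)$ if $a+b$ is even, and $\nu_p(y)P(y)$ if $a+b$ is odd. Here $P$ is a polynomial satisfying
\begin{equation}\label{pal}
P(y)=(py^2)^{\lfloor(a+b)/2\rfloor}P\bigl(1/(py)\bigr),
\end{equation}
and $P(1/p)=\langle u,u'\rangle$ when $a+b$ is even.
\end{lem}

\begin{proof}
Let $q=-p^{-1/2}$ and $\rho(z)=(q^2z^2;q^4)_\infty/(q^4z^2;q^4)_\infty$, so that $\rho(\sqrt p\,y)=\nu_p(y)$. The algebra $U_q(\widehat{\mathfrak{sl}}_2)$ has generators $E_i,F_i,T_i^{\pm1}$ ($i=0,1$) and coproduct
\[
E_i\mapsto E_i\otimes1+T_i\otimes E_i,\qquad F_i\mapsto F_i\otimes T_i^{-1}+1\otimes F_i,\qquad T_i\mapsto T_i\otimes T_i .
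\]
It acts on $\mathbb C^2_\zeta=\mathbb Cv_+\oplus\mathbb Cv_-$ by
\[
E_0v_+=\zeta v_-,\quad E_1v_-=\zeta v_+,\quad F_0v_-=\zeta^{-1}v_+,\quad F_1v_+=\zeta^{-1}v_-,
\]
and $T_1v_\pm=T_0^{-1}v_\pm=q^{\pm1}v_\pm$. Let $\cV_0,\cV_1$ be the two irreducible highest weight modules of level one, with their principal grading $D$. We use the following facts from \cite[Chapter 6 and Appendix A]{JM}; see also \cite{JKKKM}.
\begin{itemize}
\item[(a)] There are intertwiners $\Phi(\zeta):\cV_i\to\cV_{1-i}\otimes\mathbb C^2_\zeta$ and $\Phi^*(\zeta):\cV_i\otimes\mathbb C^2_\zeta\to\cV_{1-i}$, with values in the completions. They are unique once their coefficient between highest weight vectors is set equal to $1$. Their components satisfy $\Phi_\ve(\zeta)=\zeta^D\Phi_\ve(1)\zeta^{-D}$ and $\Phi^*_\ve(\zeta)=\Phi_{-\ve}(-\zeta/q)$. On each $\cV_i$, one of $\Phi_\pm$ shifts degrees by even integers and the other by odd integers. The diagram automorphism $\cV_0\simeq\cV_1$ exchanges $\Phi_+$ and $\Phi_-$.
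\item[(b)] The operator $\sum_\ve\Phi^*_\ve(\zeta)\Phi_\ve(\zeta)$ is the scalar $(q^4;q^4)_\infty/(q^2;q^4)_\infty$, which is $c_p$.
\item[(c)] With $z=\zeta_2/\zeta_1$, each matrix coefficient of $\Phi_{\ve_1}(\zeta_1)\Phi_{\ve_2}(\zeta_2)$ is $\rho(z)/(1-q^2z^2)$ times a Laurent polynomial. As meromorphic functions,
\[
\Phi_{\ve_2}(\zeta_2)\Phi_{\ve_1}(\zeta_1)=\frac{z\rho(1/z)}{\rho(z)}\sum_{\ve_1',\ve_2'}\overline R^{\,\ve_1'\ve_2'}_{\ve_1\ve_2}(1/z)\,\Phi_{\ve_1'}(\zeta_1)\Phi_{\ve_2'}(\zeta_2).
\]
The symmetric six-vertex matrix $\overline R(\zeta)$ fixes $v_\pm\otimes v_\pm$ and multiplies $v_+\otimes v_-+v_-\otimes v_+$ by $(\zeta+q)/(1+q\zeta)$.
\end{itemize}

Give $\cV_i$ the contravariant form for which $T_j^\dagger=T_j$ and $F_j^\dagger=qT_j^{-1}E_j$. This form is positive definite. Indeed, in the Fock space of \cite{MM} it is the restriction of the form that makes the partitions orthonormal, up to the symmetry $q\leftrightarrow1/q$ of the formulas there. The involution $\dagger$ respects the coproduct, and $\mathbb C^2_1$ is unitary for it. Hence $\Phi(1)^\dagger$ is an intertwiner, and uniqueness gives $\Phi_\ve(1)^\dagger=\Phi_{-\ve}(\sqrt p)$.

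Identify $\cV_1$ with $\cV_0$, and let $V$ be the real form of $\cV_0$. Since $V_{d+1}=F_0V_d+F_1V_d$, the dimensions are as stated. Put $\Theta=\Phi_++\Phi_-$. Then $\Theta(1)^\dagger=p^{D/2}\Theta(1)p^{-D/2}$, so that $H=p^{D/2}\Theta(1)$ is symmetric. We take its blocks for the $H_{de}$.

Write $\kappa(z)=K(u,u';z/\sqrt p)$. The coefficient of $\Theta(\zeta_1)\Theta(\zeta_2)$ between $u$ and $u'$ is $\zeta_1^b\zeta_2^{-a}p^{-b/2}\kappa(z)$. It comes from the terms with $\ve_1=-\ve_2$ if $a+b$ is even, and from those with $\ve_1=\ve_2$ if $a+b$ is odd. In these two cases (c) gives respectively
\[
\frac{(1+qz)\kappa(z)}{\rho(z)}=z^{a+b}\frac{(1+q/z)\kappa(1/z)}{\rho(1/z)},\qquad
\frac{\kappa(z)}{\rho(z)}=z^{a+b-1}\frac{\kappa(1/z)}{\rho(1/z)}.
\]
The left sides are rational, with no finite poles outside $z=\pm1/q$. The right sides are regular at these two points. So both are polynomials, and \eqref{pal} follows. Finally, (b) says that $K(u,u';1/p)=c_p\langle u,u'\rangle$ when $a+b$ is even.
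\end{proof}

We record some consequences. On vectors of a given parity, $p^{-D/2}H$ is $\sqrt{c_p}$ times an isometry. By symmetry,
\begin{equation}\label{Hde}
\|H_{de}\|^2\le c_p\,p^{\min(d,e)}.
\end{equation}
Let $\se_0,\se_1$ be unit vectors spanning $V_0,V_1$. The conditions on $P$ force
\begin{equation}\label{K01}
\begin{aligned}
K(\se_0,\se_0;y)&=(1+y)\nu_p^\circ(y),\\
K(\se_1,\se_1;y)&=\bigl(1+(p-1)y^2+py^3\bigr)\nu_p^\circ(y).
\end{aligned}
\end{equation}
Thus $H_{11}=0$, and we choose the sign of $\se_1$ so that $H_{10}=1$. Also $K(u,u;1)=2c_pp^a\|u\|^2$ for $u\in V_a$.

\section{States and operators}

For each $p$ fix a homogeneous orthonormal basis of $V$ containing $\se_0$ and $\se_1$. A \emph{state} is a family $x=(x_p)$ of basis vectors, almost all equal to $\se_0$. Let $\cX$ be the set of states, $d_p(x)$ the degree of $x_p$, and $|x|=\prod p^{d_p(x)}$. At most $Y^2$ states have $|x|\le Y$. The odd squarefree integers are identified with the states having all $d_p\le1$. Define
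\[
[x,y]=\prod_p\iota_p(x,y)\langle x_p,Hy_p\rangle\ \prod_{p\ne p'}\Bigl(\frac{p'}{p}\Bigr)^{d_p(x)d_{p'}(y)},
\]
where $\iota_p(x,y)=i$ if $p\equiv3\bmod4$ and $d_p(x)d_p(y)$ is odd, and $\iota_p(x,y)=1$ otherwise. Then $[m,n]=\js nm$ for odd squarefree $m,n$. Quadratic reciprocity gives
\begin{equation}\label{recip}
[y,x]=(-1)^{(|x|-1)(|y|-1)/4}\,\overline{[x,y]}.
\end{equation}

Let $\nu(s)=\prod_p\nu_p(p^{-s})=\prod_{j\ge0}\zeta_2(2s+2j+1)/\zeta_2(2s+2j)$. For $f\in C_c^\infty(\mathbb R)$, the operator $\psi(f)$ on $\ell^2(\cX)$ has entries
\[
\psi(f)(x,y)=\sqrt{8/\nu(1)}\ \frac{[x,y]}{\sqrt{|x|}}\,f\Bigl(\log\frac{|x|}{|y|}\Bigr).
\]
For $\alpha\in(\mathbb Z/8\mathbb Z)^*$, let $P_\alpha$ be the projection on the states with $|x|\equiv\alpha\bmod8$. For $\delta\in\{\pm1,\pm2\}$ put $\chi_\delta=\js{\delta}{\cdot}$, and use the same letter for multiplication by $\chi_\delta(|x|)$. Thus $P_\alpha=\frac14\sum_\delta\chi_\delta(\alpha)\chi_\delta$.

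\subsection{A functional equation}
Fix $\delta$ and two states $y_1,y_2$, of classes $\beta,\beta'$ modulo $8$. Put $Y=|y_1||y_2|$ and
\[
Z(s)=\sum_x\overline{[x,y_1]}\,[x,y_2]\,\chi_\delta(|x|)\,|x|^{-s}\qquad(\Re s>1).
\]
Let $\chi$ be the primitive character attached to $\mathbb Q(\sqrt{\delta Y})$. Let $\mathfrak a$ be its parity and $\mathfrak f$ the $2$-part of its conductor. The \emph{type} $\tau=(\mathfrak a,\mathfrak f,\chi(2))$ depends only on $\delta$ and $\beta\beta'$. We write $\tau=0$ for the type $(0,1,1)$, which occurs exactly when $\delta=1$ and $\beta=\beta'$. Put
\[
G_\tau(s)=\frac{\mathfrak f^{s/2}\,\Gamma_{\mathbb R}(s+\mathfrak a)}{(1-\chi(2)2^{-s})\,\nu(s)} .
\]

\begin{lem}\label{FE}
The function $Y^{s/2}G_\tau(s)Z(s)$ is invariant under $s\mapsto1-s$. It is entire unless $\delta=1$ and $y_1=y_2$. In that case its only poles are at $0$ and $1$, and $Z$ has residue $\nu(1)/2$ at $1$.
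\end{lem}

\begin{proof}
The series is an Euler product with factors $K(y_{1,p},y_{2,p};\pm p^{-s})$. When the two degrees have the same parity, the sign is $\chi(p)$. Otherwise $p$ is ramified, and the odd part of $K$ may be multiplied by $\pm i$; this is harmless, since the even and odd parts of $P$ each satisfy \eqref{pal}. Hence $Z(s)$ is $\nu(s)(1-\chi(2)2^{-s})L(s,\chi)$ times a finite product of polynomials satisfying \eqref{pal}. The symmetry follows because $\chi$ has root number $1$. If $\chi$ is trivial, the product of the polynomials at $s=1$ is $\prod_p\langle y_{1,p},y_{2,p}\rangle$.
\end{proof}

\subsection{A positive weight}
Let $\xi$ be Riemann's xi function, and put
\[
Z_0(s)=\prod_{j\ge1}\zeta_2(2s+2j),\qquad Z_1(s)=\prod_{j\ge1}\zeta_2(2s+2j+1).
\]
With $I(s)=\xi(2s+1)\Gamma(\frac{s+1}2)Z_1(s)$, define
\[
W_\tau(s)=(2s-1)I(s)I(1-s)G_\tau(s).
\]

\begin{lem}\label{weight}
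In the strip $-\frac12<\Re s<2$ we have $W_\tau(s)=\int w_\tau(r)e^{sr}dr$, where $w_\tau$ is continuous and $w_\tau(r)\ll_\sigma e^{-\sigma r}$ for each $\sigma\in(-\frac12,2)$. The function $W_\tau$ does not vanish at $\frac12$ or on the line $\Re s=1$. Moreover $w_0\ge0$.
\end{lem}

\begin{proof}
The duplication formula gives
\[
W_0(s)=4(2\sqrt\pi)^{-s}\xi(2s)\xi(3-2s)\Gamma(s+\tfrac32)\Gamma(1-\tfrac s2)Z_0(s)Z_1(1-s)\frac{1+2^{-s}}{1-2^{-2s-1}}.
\]
In the strip, every factor is the Laplace transform of a positive measure; for $\xi$ see \cite[\S10.1]{Tit}. Next,
\[
\frac{W_\tau(s)}{W_0(s)}=\mathfrak f^{s/2}\,\frac{\Gamma_{\mathbb R}(s+\mathfrak a)}{\Gamma_{\mathbb R}(s)}\,\frac{1-2^{-s}}{1-\chi(2)2^{-s}} .
\]
So each $W_\tau$ is holomorphic in the strip and decays exponentially on vertical lines. The non-vanishing follows from $\zeta(1+it)\ne0$.
\end{proof}

\subsection{The identity}
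Put $(f|g)=\int\overline fg\,(1+e^{-\lambda})\,d\lambda$ and $\|f\|_*^2=(f|f)+(f'|f')$.

\begin{thm}\label{exchange}
Let $\tau$ be the type of $(\delta,\beta\beta')$. Let $\sigma$ be multiplication by $\chi_\delta(|x|)(-1)^{(|x|-1)(\beta-\beta')/4}$. Then
\begin{multline}\label{key}
\int w_\tau(r)\,P_\beta\Bigl(e^r\psi(f^r)^*\chi_\delta\,\psi(g^r)+\psi(g^{-r})\,\sigma\,\psi(f^{-r})^*\Bigr)P_{\beta'}\,dr\\
=4W_0(1)\,1_{\tau=0}\,(f|g)\,P_\beta .
\end{multline}
Moreover $\|\psi(f)\|\ll\|f\|_*$.
\end{thm}

\begin{proof}
We compare the entries at $(y_1,y_2)$. Put $u_x=\log(|x|/\sqrt Y)$ and $v=\frac12\log(|y_2|/|y_1|)$. Let $\Psi(u)=\overline{f(u+v)}g(u-v)$ and $F(s)=\int\Psi(u)e^{(s-1)u}du$. By Lemma~\ref{FE}, the function
\[
W_\tau(s)Y^{s/2}Z(s)\bigl(F(s)+F(1-s)\bigr)
\]
changes sign under $s\mapsto1-s$. Its integral on $\Re s=\frac12$ therefore vanishes, and $\frac1{2\pi i}$ times its integral on $\Re s=\frac32$ is its residue at $1$. This residue is $\frac12\nu(1)W_0(1)\sqrt Y(f|g)$ if $\delta=1$ and $y_1=y_2$, and is zero otherwise. Integrating term by term, we find that it also equals
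\[
\int w_\tau(r)\sum_x\overline{[x,y_1]}[x,y_2]\chi_\delta(|x|)\Bigl(\frac{e^r\sqrt Y}{|x|}\Psi(u_x-r)+\Psi(r-u_x)\Bigr)dr .
\]
Multiply by $8/(\nu(1)\sqrt Y)$ and apply \eqref{recip} to the second term. This is \eqref{key}.

Now take $f=g$ and $\tau=0$. Both terms on the left of \eqref{key} are non-negative forms on finitely supported vectors, and $w_0\gg1$ on some interval $J$. Hence $\int_J\|\psi(f^r)P_\beta b\|^2dr\ll(f|f)\|b\|^2$. The same bound for $f'$ and Sobolev's inequality in $r$ give the last assertion.
\end{proof}

Take for $f$ a bump function equal to $1$ near $\log(X/Y)$. We obtain the dyadic bound of \cite{JLT}, extended to states:
\begin{equation}\label{dyadic}
\bigl\|([x,y])_{|x|\sim X,\ |y|\sim Y}\bigr\|^2\ll X+Y .
\end{equation}

\subsection{Unitarity}
Put $S_\tau(s)=G_\tau(1-s)/G_\tau(s)=-W_\tau(1-s)/W_\tau(s)$.

\begin{lem}\label{unitary}
We have $S_\tau(1)=-4\cdot1_{\tau=0}$. For $\Re s=1$ and any class $\alpha$, the $4\times4$ matrix
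\[
\cM^\alpha_{\beta\beta'}(s)=\frac14\sum_\delta\chi_\delta(\alpha)S_{\tau(\delta,\beta\beta')}(s)
\]
is unitary.
\end{lem}

\begin{proof}
Write $s=1+iu$, $s'=1-s$ and $\varpi=2^{-s'}$. Then
\[
S_\tau(s)=\Gamma_{\mathfrak a}\cdot\mathfrak f^{1/2-s}\,\frac{1-\chi(2)/(2\varpi)}{1-\chi(2)\varpi}\cdot\frac{\nu(s)}{\nu(s')},
\qquad
\frac{\nu(s)}{\nu(s')}=\frac{\nu(s)}{\nu(\bar s)}\,\frac{\zeta_2(2s')}{\zeta_2(1+2s')}.
\]
Here $\Gamma_0=2(2\pi)^{-s'}\Gamma(s')\cos(\pi s'/2)$, and $\Gamma_1$ is the same with a sine. The first assertion follows on letting $s'\to0$.

The entries of $\cM^\alpha$ depend only on $\beta\beta'$, so the characters modulo $8$ diagonalize it. Summing over $\delta$ and $\beta\beta'$, we find the eigenvalues
\[
\frac{\Gamma_0\pm\Gamma_1}4\cdot\frac{J}{1-\varpi^2}\cdot\frac{\nu(s)}{\nu(s')}.
\]
The number $J$ is $\varpi^{-2}(1\pm\sqrt2(\varpi^{-1}-\varpi))$ for the trivial character, $2-\varpi^{-2}$ for $\chi_{-1}$, and $2\varpi-\varpi^{-1}$ for $\chi_{\pm2}$. In all cases $|J|=|2-\varpi^2|$. The eigenvalues thus have modulus $\frac12|\Gamma_0\pm\Gamma_1|\,|\zeta(2iu)/\zeta(1-2iu)|$. This equals $1$, because
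\[
|\Gamma_0\pm\Gamma_1|^2=\frac{4\pi\coth\pi u}{u}=4\Bigl|\frac{\zeta(1-2iu)}{\zeta(2iu)}\Bigr|^2 .\qedhere
\]
\end{proof}

\part{The upper bound}

\section{Proof of Theorem~\ref{weighted}}

We prove more generally that, for $v$ supported on the states with $|x|\sim X$,
\begin{equation}\label{wstates}
\sum_{|y|\le X}\log\frac{2X}{|y|}\,\Bigl|\sum_x\overline{[x,y]}\,v(x)\Bigr|^2\ll X\log(2X)\,\|v\|^2 .
\end{equation}

\subsection{A family of windows}
Let $\cL=\log2X$ and $L_j=2^j(1+\sqrt\cL)$ for $j\ge0$. Fix a real smooth $\varphi$, supported in $[1,6]$ and equal to $1$ on $[2,5]$. Put $\omega_j(\lambda)=L_j^{1/2}\varphi(\lambda/L_j)$. For $|t|\le1$, let $\psi_{j,t}$ and $\psi^r_{j,t}$ be the operators attached to $\omega_j(\lambda)e^{it\lambda}$ and $\omega_j^r(\lambda)e^{it\lambda}$. Theorem~\ref{exchange} gives
\begin{equation}\label{edge}
\|\psi^r_{j,t}-\psi_{j,t}\|\ll\epsilon(r),\qquad\text{where }\epsilon(r)=|r|(1+e^{-r/2}).
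\end{equation}

For a family $b=(b_{j,t})$ of vectors, put
\[
Tb=\sum_j\int_{-1}^1\psi_{j,t}b_{j,t}\,dt,\qquad\|b_j\|^2=\int_{-1}^1\|b_{j,t}\|^2dt,\qquad\|b\|^2=\sum_j\|b_j\|^2 .
\]
We say that $b$ has \emph{level} $\mu$ if each $b_{j,t}$ is supported on $|y|\le e^{\mu-L_j}$. Let $\cK(\mu)$ be the supremum of $\|P_\alpha Tb\|^2$ over all $\alpha$ and all $b$ of level $\mu$ with $\|b\|\le1$. If $v$ is supported on $|x|\le e^\mu$, then $T^*v$ has level $\mu$. Hence
\begin{equation}\label{dualK}
\|T^*P_\alpha v\|^2\le\cK(\mu)\,\|P_\alpha v\|^2 .
\end{equation}

\begin{lem}\label{Klem}
We have $\cK(\cL)\ll\cL$.
\end{lem}

\begin{proof}
Let $b$ have level $\mu\le\cL$, and put $\Xi=\sum_jL_j\|b_j\|^2$. Cauchy's inequality gives
\begin{equation}\label{Xi}
\|b\|\le\sum_j\|b_j\|\ll(\Xi/L_0)^{1/2}.
\end{equation}
Put $s=1+i(t-t')$. We apply \eqref{key} to $f=\omega_je^{it\lambda}$ and $g=\omega_{j'}e^{it'\lambda}$, divide by $W_\tau(s)$, and average over $\delta$. This gives
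\begin{multline}\label{three}
P_\beta\psi_{j,t}^*P_\alpha\psi_{j',t'}P_{\beta'}=1_{\beta=\beta'}\frac{W_0(1)}{W_0(s)}(f|g)P_\beta\\
+\sum_\gamma(-1)^{(\gamma-1)(\beta-\beta')/4}\cM^{\alpha\gamma}_{\beta\beta'}(s)\,P_\beta\psi_{j',t'}P_\gamma\psi_{j,t}^*P_{\beta'}+\mathcal R .
\end{multline}
The remainder $\mathcal R$ is a combination, with bounded coefficients, of the four operators
\begin{multline*}
\frac1{W_\tau(s)}\int w_\tau(r)P_\beta\Bigl\{e^{sr}\bigl(\psi^{r*}_{j,t}\chi_\delta\psi^r_{j',t'}-\psi^*_{j,t}\chi_\delta\psi_{j',t'}\bigr)\\
+e^{(1-s)r}\bigl(\psi^{-r}_{j',t'}\sigma\psi^{-r*}_{j,t}-\psi_{j',t'}\sigma\psi^*_{j,t}\bigr)\Bigr\}P_{\beta'}\,dr .
\end{multline*}
We insert \eqref{three} into $\|P_\alpha Tb\|^2$ and bound the three contributions. On $[-2,2]$, the function $u\mapsto1/W_\tau(1+iu)$ is the Fourier transform of an integrable function. So the factors $1/W_\tau(s)$ and $e^{i(t-t')r}$ may be absorbed by multiplying $b_{j,t}$ by unimodular functions of $t$, at a bounded cost.

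The first term contributes $O(\Xi)$, by Plancherel's formula and the bounded overlap of the $\omega_j$.

For the second term, the signs amount to conjugation by a diagonal matrix. By Lemma~\ref{unitary}, Cauchy's inequality and \eqref{dualK}, its contribution is at most
\[
\sum_{j,j',\beta,\gamma}\iint\|P_\gamma\psi_{j,t}^*P_\beta b_{j',t'}\|^2dt\,dt'\le\sum_{j'}\cK(\mu-L_{j'})\|b_{j'}\|^2 .
\]
Note that the constant here is exactly $1$.

In $\mathcal R$ we write $\psi^{\pm r}=\psi+(\psi^{\pm r}-\psi)$. Each resulting term contains at least one difference, which we bound by \eqref{edge}. Any other factor is bounded by the definition of $\cK(\cL)$ or by \eqref{dualK}. By Lemma~\ref{weight}, the functions $e^r(\epsilon(r)+\epsilon(r)^2)$ and $\epsilon(-r)+\epsilon(-r)^2$ are integrable against $|w_\tau|$. So $\mathcal R$ contributes
\[
\ll\sqrt{\cK(\cL)}\,\|b\|\sum_j\|b_j\|+\Bigl(\sum_j\|b_j\|\Bigr)^2\ll\frac{1+\sqrt{\cK(\cL)}}{L_0}\,\Xi,
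\]
by \eqref{Xi}.

With $C_1=C(1+\sqrt{\cK(\cL)}/L_0)$ and $C$ absolute, we have shown that
\[
\cK(\mu)\le\max_{L_j\le\mu}\bigl(C_1L_j+\cK(\mu-L_j)\bigr).
\]
Since $\cK(\mu)=0$ for $\mu<L_0$, induction gives $\cK(\mu)\le C_1\mu$. As $L_0^2\ge\cL$ and $\cK(\cL)$ is finite, the lemma follows.
\end{proof}

\subsection{Conclusion}
Apply \eqref{dualK} to $v(x)\sqrt{|x|}$. If $2L_j+1\le\log(X/|y|)\le4L_j+1$, then $\omega_j(\log(|x|/|y|))=L_j^{1/2}$ for all $|x|\sim X$. Therefore
\[
\int_{-1}^1\sum_{\log(X/|y|)\ge2L_0+1}\log\frac{2X}{|y|}\,\Bigl|\sum_x\overline{[x,y]}\,v(x)\Bigl(\frac{|x|}X\Bigr)^{-it}\Bigr|^2dt\ll X\cL\|v\|^2 .
\]
The same bound holds for $v(x)\log(|x|/X)$. Sobolev's inequality in $t$ then bounds the value at $t=0$. By \eqref{dyadic}, the remaining $y$ contribute $O(XL_0^2\|v\|^2)$. This proves \eqref{wstates} and Theorem~\ref{weighted}.

\section{The upper bound in Theorem~\ref{main}}

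Write $m=m_0b^2$ and $n=n_0c^2$ with $m_0,n_0$ squarefree. Then
\[
\Bigl(\frac nm\Bigr)=\Bigl(\frac{n_0}{m_0}\Bigr)1_{(n_0c,b)=1}\sum_{e\mid(m_0,c)}\mu(e).
\]
Let $X$ be the power of two with $m_0\sim X$. We first treat the terms with $n_0\le X$.

Fix $b$, $X\le2M/b^2$ and $e\le X$. Put $X'=X/e$ and $m_0=em'$, and sum over $c$. We obtain a bilinear form in $\js{n_0}{m'}$. Its coefficients $v(m')$ are bounded and supported on $m'\sim X'$. Its coefficients in $n_0$ are $O(e^{-1}\sqrt{N/n_0})$, so they have $\ell^2$-norm $O(\sqrt N/e)$ on each dyadic range. For $Y=2^jX'$, put
\[
t_Y^2=\sumf_{n_0\sim Y}\Bigl|\sumf_{m'}v(m')\Bigl(\frac{n_0}{m'}\Bigr)\Bigr|^2 .
\]
The form is $\ll e^{-1}\sqrt N\sum_Yt_Y$, the sum being over $Y\le2\min(X,N)$. By \eqref{dyadic}, the $Y>X'$ contribute $O(\sqrt{XX'})$ to $\sum t_Y$. For the other $Y$ we have
\[
\frac1{\log(2X'/Y)}\ll\frac{\log(4M/X')}{\log(4M/Y)},\qquad
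\log M\sum_{1\le Y\le2N}\frac1{\log(4M/Y)}\ll(\log N)(1+\log R).
\]
Cauchy's inequality and Theorem~\ref{weighted} thus bound the form by
\[
\ll\frac{X\sqrt N}{e^{3/2}}\,\log\frac{4eM}X\,\sqrt{(\log N)(1+\log R)} .
\]
Summing over $e$, $X$ and $b$ gives $O(M\sqrt{N\log N}\sqrt{1+\log R})$.

For the terms with $n_0>X$ we use reciprocity and exchange the roles of $m$ and $n$. The same argument bounds them by $N\sqrt{M\log N\log\log 3N}$. This is acceptable, since $\log\log 3N\ll(1+\log R)M/N$. \qed

\part{The lower bound}

Throughout this part $M$ is large and $2\le k\le\cL^{1/100}$. We set
\[
\cL=\log M,\qquad L=\frac{c\cL}{16k},\qquad\Lambda=\frac Lk,\qquad\eta=\frac1\Lambda\ll\cL^{-0.98}.
\]
The constant $c\le1/100$ is fixed in Lemma~\ref{PV}. We let $\ell$ run over the primes $\ell\equiv1\bmod8$ in $(U,2U]$, where $U=e^{L/4}$, and $\EE_\ell$ denotes the average over them.

\section{Slow modes}

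A \emph{slow mode} is a real $f\in C_c^\infty$, supported in $[\Lambda,\infty)$, with $\|f\|_2=1$ and $\|f'\|_2+\|f''\|_2\ll\eta$. It satisfies $\|\psi(f^r)-\psi(f)\|\ll\eta\,\epsilon(r)$. We write $\psi_1(f)=P_1\psi(f)P_1$.

\begin{lem}\label{CAR}
For slow modes $f$ and $g$ we have
\begin{gather}
P_\beta\psi(f)^*P_\alpha\psi(g)P_{\beta'}=1_{\beta=\beta'}P_\beta\bigl(\langle f,g\rangle-\psi(g)\psi(f)^*\bigr)P_\beta+O(\eta),\label{II}\\
\psi_1(f)\psi_1(g)=-\psi_1(g)\psi_1(f)+O(\eta).\label{I}
\end{gather}
In particular $\|P_\alpha\psi(f)\|\le1+O(\eta)$.
\end{lem}

\begin{proof}
Removing the shifts in \eqref{key} costs $O(\eta)$. The two terms then carry the weights $W_\tau(1)$ and $W_\tau(0)=4W_0(1)1_{\tau=0}$. Dividing by $W_\tau(1)$ and averaging over $\delta$ gives \eqref{II}.

Put $\tilde f(\lambda)=f(-\lambda)e^{\lambda/2}$. By \eqref{recip}, we have $P_1\psi(\tilde f)^*=P_1\psi(f)$ and $\psi(\tilde f)^*P_1=\psi(f)P_1$. Also $(\tilde f|g)=0$. So \eqref{key} for $\tilde f$ and $g$, with $\beta=\beta'=1$, reads
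\[
\int w_\tau(r)e^{r/2}P_1\bigl(\psi(f^{-r})\chi_\delta\psi(g^r)+\psi(g^{-r})\chi_\delta\psi(f^r)\bigr)P_1\,dr=0 .
\]
We remove the shifts, divide by $W_\tau(\frac12)$ and average over $\delta$. This gives \eqref{I}.
\end{proof}

\subsection{Isolating one prime}
Fix $p$, and write $\ell^2(\cX)=V\otimes\ell^2(\cX^\circ)$, where $\cX^\circ$ is the set of states with $d_p=0$. Let $\psi^\circ$ be the compression of $\psi$ to $\cX^\circ$, and let $Q_{p,d}$ be the projection on the states with $d_p=d$. Let $\chi$ and $\chi'$ be the multiplications by $\js p{|x|}$ and $\js{|x|}p$ on $\ell^2(\cX^\circ)$. Up to a unimodular constant that depends only on the parities of $d$ and $e$,
\begin{equation}\label{block}
Q_{p,d}\,\psi(h)\,Q_{p,e}=p^{-d/2}H_{de}\otimes\chi^e\,\psi^\circ\bigl(h^{(e-d)\log p}\bigr)\chi'^{\,d}.
\end{equation}
For a slow mode $h$, Theorem~\ref{exchange} therefore gives
\begin{equation}\label{blocknorm}
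\|Q_{p,d}\,\psi(h)\,Q_{p,e}\|^2\ll\|H_{de}\|^2\bigl(p^{-d}+p^{-e}e^{-\Lambda}\bigr).
\end{equation}
If $v$ is supported on $d_p\le1$, then \eqref{K01} yields
\begin{align}
\|Q_{p,\ge1}\psi(h)v\|^2&\ll(p^{-1}+e^{-\Lambda})\|v\|^2,\label{ge1}\\
\|Q_{p,\ge2}\psi(h)v\|^2&\ll(p^{-2}+p^{-1}e^{-\Lambda})\|v\|^2+(p^{-1}+e^{-\Lambda})\|Q_{p,1}v\|^2 .\label{ge2}
\end{align}

\subsection{Twists}
Let $X_\ell$ be multiplication by $\js\ell{|x|}$, and put $\upsilon=\log U=L/4$.

\begin{lem}\label{twist}
If $f$, $f^{-\upsilon}$ and $g$ are slow modes, then
\[
\psi_1(g)X_\ell\psi_1(f)Q_{\ell,0}=-\psi_1(f^{-\upsilon})X_\ell\psi_1(g^\upsilon)Q_{\ell,0}+O(\eta).
\]
\end{lem}

\begin{proof}
Let $Y_\ell$ replace $\se_0$ by $\se_1$ at $\ell$, and annihilate the states with $d_\ell\ge1$. Then $Q_{\ell,0}\psi(h)Y_\ell=X_\ell\psi(h^{\log\ell})Q_{\ell,0}$. By \eqref{ge1}, any slow mode $h$ satisfies
\[
\psi_1(h)Y_\ell=X_\ell\psi_1(h^\upsilon)Q_{\ell,0}+O(\eta).
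\]
Apply this with $h=f^{-\upsilon}$, then use \eqref{I}, and apply it again with $h=g$.
\end{proof}

The factor $Q_{\ell,0}$ is harmless on average. If $v$ is independent of $\ell$ and supported on $|x|\le M$, then $\EE_\ell\|(1-Q_{\ell,0})v\|^2\ll\cL^2U^{-1}\|v\|^2$.

\section{Products of operators are nearly supported on integers}

Let $\Pi_z$ be the projection on the states with $d_p\le z$ for $p\le z$ and $d_p\le1$ for $p>z$. Such a state is a pair $(\theta,n)$. The \emph{pattern} $\theta$ collects the components at the primes $p\le z$, and it lies in a finite set. The integer $n$ is odd, squarefree and free of prime factors up to $z$. We have
\begin{equation}\label{pattern}
[(\theta',m),(\theta,n)]=[\theta',\theta]\Bigl(\frac{|\theta|}m\Bigr)\Bigl(\frac n{|\theta'|}\Bigr)\Bigl(\frac nm\Bigr).
\end{equation}
Let $\mathbf 1$ be the unit vector at the state of size $1$.

\begin{lem}\label{tight}
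For each $\ve>0$ there is a $z$ with the following property when $M$ is large. Let $v$ be obtained from $\mathbf 1$ by at most $k+2$ operators, each of the form $\psi_1(h)$ or $\psi_1(h)X_\ell$ with $h$ a slow mode. Assume that all sizes remain below $M^3$. Then $\|(1-\Pi_z)v\|\le\ve$.
\end{lem}

\begin{proof}
Put $Z=\cL^{1/10}$. Let $\Pi'$ be the projection on the states such that, for every $p$, either $d_p\le1$ or $p^{d_p}\le Z$. Let $v_0=\mathbf 1,v_1,\dots$ be the vectors obtained by inserting $\Pi'$ after each operator. Their norms are bounded, by Lemma~\ref{CAR}.

\emph{Small primes.} We claim that
\begin{equation}\label{geom}
\|Q_{p,d}v_j\|^2\ll(2/p)^d\qquad(p\le\sqrt Z).
\end{equation}
We first show that, for any $b_0,b_1\in\ell^2(\cX^\circ)$,
\begin{equation}\label{pauli}
\bigl\|P_\alpha\bigl(\psi^\circ(h)b_0+\chi\psi^\circ(h)b_1\bigr)\bigr\|^2\le\bigl(c_p^{-1}+O(\eta\log p)\bigr)\bigl(\|b_0\|^2+\|b_1\|^2\bigr).
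\end{equation}
Let $u_0$ and $u_1$ be the even and odd parts of $\sum_eH_{e0}\se_0$. By \eqref{K01}, both have squared norm $c_p$, and their components decay geometrically. Consider the $\se_0$-component of $P_\alpha\psi(h)(u_0\otimes b_0+u_1\otimes b_1)$. By \eqref{block}, it is $c_p$ times the vector in \eqref{pauli}, up to $O(\eta\log p\,(\|b_0\|+\|b_1\|))$. So \eqref{pauli} follows from $\|P_\alpha\psi(h)\|\le1+O(\eta)$.

Now let $u\in V$ have a single parity and involve only degrees $d$ with $p^d\le Z$. Write $v[u]\in\ell^2(\cX^\circ)$ for the contraction of $v$ with $u$. Let $\mu_j$ be the least constant such that $\|v_j[u]\|^2\le\mu_j\|p^{-D/2}u\|^2$ for all such $u$. Then $\mu_0=1$. Neither $X_\ell$ nor $\Pi'$ increases $\|v[u]\|$.

Let $u_0'$ and $u_1'$ be the even and odd parts of $Hp^{-D/2}u$, truncated to these degrees. Removing the shifts in \eqref{block} costs $O(Z\eta\|u\|)$. Hence \eqref{pauli} gives
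\begin{align*}
\|v_{j+1}[u]\|^2&\le\bigl(c_p^{-1}+O(\eta\log p)\bigr)\bigl(\|v_j[u_0']\|^2+\|v_j[u_1']\|^2\bigr)+O(Z\eta\|u\|^2)\\
&\le\bigl(c_p^{-1}+O(\eta\log p)\bigr)\mu_j\|p^{-D/2}Hp^{-D/2}u\|^2+O(Z\eta\|u\|^2).
\end{align*}
The last norm squared is $c_p\|p^{-D/2}u\|^2$, and $\|u\|^2\le Z\|p^{-D/2}u\|^2$. Thus
\[
\mu_{j+1}\le\mu_j\bigl(1+O(\eta\log p)\bigr)+O(Z^2\eta).
\]
So $\mu_j\ll1$, and \eqref{geom} follows from $\dim V_d\le2^d$.

\emph{The cost of inserting $\Pi'$.} Let $p\le\sqrt Z$ and $p^d>Z$. By \eqref{Hde}, \eqref{blocknorm} and \eqref{geom}, one step sends a squared norm $\ll(2/p)^d+e^{-\Lambda}$ to degree $d$. Since $(2/p)^d\le Z^{-1/4}(2p^{-3/4})^d$ and $d\ll\cL$, the total is $O(Z^{-1/4})$.

Let $p>\sqrt Z$. Then \eqref{ge1} gives $\|Q_{p,1}v_j\|^2\ll p^{-1}+e^{-\Lambda}$, and also $\sum_p\|Q_{p,1}v_j\|^2\ll\cL$. By \eqref{ge2}, the primes $\sqrt Z<p\le M^3$ cost $O(Z^{-1/2})$ in squared norm.

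The last $v_j$ therefore differs from $v$ by $O(kZ^{-1/8})=o(1)$. By \eqref{geom} it satisfies $\|(1-\Pi_z)v_j\|^2\ll1/z$.
\end{proof}

\section{Two mean values}

For a finitely supported $w$, put $F_w(x)=\sum_y[x,y]w(y)$.

\begin{lem}\label{PV}
The following holds for a small enough absolute constant $c$. Let $\Pi$ be the identity or $\Pi_z$, and let $h\in C_c^\infty(0,\infty)$. Let $w=P_1w$ be supported on $|y|\le M^c$. Then for $X\ge\sqrt M$,
\[
\sum_xh\Bigl(\frac{|x|}X\Bigr)\frac{|\Pi P_1F_w(x)|^2}{|x|}=\mathcal Q_\Pi(w)\int_0^\infty h(u)\frac{du}u+O_{h,z}\bigl(M^{-1/20}\|w\|^2\bigr).
\]
Here $\mathcal Q_\Pi(w)$ is independent of $h$ and $X$, and $\mathcal Q_{\rm Id}(w)=\nu(1)\|w\|^2/8$.
\end{lem}

\begin{proof}
Expand the square and $P_1$. We meet the series $Z(s)$, restricted to the states kept by $\Pi$. By \eqref{K01}, it is $L(s,\chi)$ times an Euler product that converges absolutely for $\Re s\ge\frac34$. Since $K(u,u;1)\ll p^a$ for unit $u\in V_a$, this product is $O_z(Y^{O(1)})$, with an absolute exponent. We apply Mellin inversion and move to $\Re s=\frac34$. When $\Pi$ is the identity, the residue is given by Lemma~\ref{FE}.
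\end{proof}

\begin{lem}\label{fourth}
Let $g$ be a slow mode supported in $[c\cL/4,3c\cL/4]$. Let $w_0$ be independent of $\ell$ and supported on $|y|\le M^{c/8}$, with $\|w_0\|\ll1$. Put $w=\Pi_z\psi_1(g)\Pi_zw_0$. Then for $X\ge\sqrt M$,
\[
\sum_{|x|\le X}\bigl(\EE_\ell|\Pi_zF_{X_\ell w}(x)|^2\bigr)^2\ll_zX .
\]
\end{lem}

\begin{proof}
By \eqref{pattern} we may fix the patterns, and treat $w$ as a function of an odd squarefree integer $n\le M^c$. Put $T=M^{c/4}$. On the multiples of $e$, the vector $w$ is $e^{-1/2}$ times a bounded combination of compressions of operators $\psi(g^{-\log e+O_z(1)})$, applied to vectors of bounded norm. Theorem~\ref{exchange} gives
\begin{equation}\label{div}
\sum_{e\mid n}|w(n)|^2\ll_z\frac1e+\frac1T .
\end{equation}

For squarefree $q$, let $\kappa(q)$ be the sum of $|w(n_1)w(n_2)|$ over the pairs for which $n_1n_2$ has squarefree part $q$. It vanishes unless $q\le T^8$. Cauchy's inequality and \eqref{div} give
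\begin{equation}\label{kappa1}
\kappa(q)\ll_z2^{\omega(q)}(q^{-1/2}+T^{-1/2})\ll q^{-1/20}.
\end{equation}
Every squarefree $n\le T^4$ has a divisor $e\le T$ with $\omega(n)\le4+9\omega(e)$. To see this, set aside the prime factors above $T$, and group the others into factors at most $T$ any two of which have product above $T$. (This device is due to van der Corput.) By Bonami's inequality \cite{Bon} and \eqref{div},
\begin{equation}\label{kappa2}
\sum_q\kappa(q)^2\le\Bigl(\sum_n3^{\omega(n)}|w(n)|^2\Bigr)^2\ll_z\Bigl(\sum_{e\le T}\frac{3^{9\omega(e)}}e\Bigr)^2\ll\cL^{2C},
\end{equation}
for an absolute $C$.

Put $\vartheta(q)=\EE_\ell\js\ell q$. We extend the outer sum to all odd $m\le X$ and expand it. The quadruples whose product is not a square contribute $O(M^{5c})$, by the P\'olya--Vinogradov inequality. The others contribute
\[
\ll X\sum_q\kappa(q)^2\bigl(|\vartheta(q)|+O(\cL^2/U)\bigr)^2 .
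\]
By \eqref{kappa2}, it remains to bound $\sum\kappa(q)^2$ over the \emph{exceptional} $q$, those with $|\vartheta(q)|>\cL^{-C}$.

Let $Q\ge2$ and $j=\lceil2\log Q/\log U\rceil$. The classical large sieve \cite[Theorem 7.13]{IK} gives $\sum_{q\le Q}|\vartheta(q)|^{2j}\ll(O(j\log U))^j$. So for $Q\le T^8$, the number of exceptional $q\le Q$ is at most $\cL^{O(j)}\ll\cL^{O(1)}Q^{1/100}$. By \eqref{kappa1}, the exceptional $q>\cL^{C'}$ contribute $O_z(1)$ when $C'$ is large. By the Siegel--Walfisz theorem, $q=1$ is the only smaller exceptional value.
\end{proof}

\section{Proof of Theorem~\ref{flat}}

\subsection{A vector in the range of $k$ operators}
Fix a real smooth $\varphi$, supported in $[0,1]$, with $\|\varphi\|_2=1$. For $1\le j\le k$, put
\[
f_j(\lambda)=\Lambda^{-1/2}\varphi\Bigl(\frac{\lambda-L}\Lambda-j+1\Bigr).
\]
These are slow modes with disjoint supports in $[L,2L]$. Let $v=\psi_1(f_k)\cdots\psi_1(f_1)\mathbf 1$, and let $v_j$ be the same product with the $j$-th factor omitted. These vectors are supported on $|x|\le M^{c/8}$. By \eqref{I},
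\[
v=\pm\psi_1(f_j)v_j+O(k\eta).
\]
We have $\psi(f_j)^*\mathbf 1=0$. Using \eqref{II} repeatedly, we see that $\psi(f_j)^*$ maps $\psi_1(f_{j-1})\cdots\psi_1(f_1)\mathbf 1$ to a vector of norm $O(k\eta)$. One more use of \eqref{II} at each step gives $\|v\|=1+o(1)$.

\subsection{Two twists}
Let $g_1$ be a slow mode supported in $[c\cL/4,c\cL/2]$. Let $g_2$ be a slow mode supported in $[\cL/2,2\cL]$ and equal to a constant $\asymp\cL^{-1/2}$ on $[0.6\cL,1.2\cL]$. For two primes $\ell,\ell'$, put
\[
\mathsf a=\psi_1(g_2)X_{\ell'}\psi_1(g_1)X_\ell v,\qquad
\mathsf b_j=\pm X_{\ell'}\psi_1(g_2^\upsilon)X_\ell\psi_1(g_1^\upsilon)v_j .
\]
We view the entries of these vectors as elements of the Hilbert space of functions of $(\ell,\ell')$, with the averaged norm. Put $h_j=f_j^{-2\upsilon}$, which is supported in $[L/2,2L]$. With the right signs, two applications of Lemma~\ref{twist} give
\begin{equation}\label{range}
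\mathsf a=\psi_1(h_j)\mathsf b_j+O(k\eta)\qquad(1\le j\le k).
\end{equation}
For reasons of size, $\psi(g_1)^*$ annihilates $X_\ell v$. So \eqref{II} shows that $w=X_{\ell'}\psi_1(g_1)X_\ell v$ has norm $1+o(1)$.

For $M^{0.7}\le|x|\le M^{1.1}$, the vector $\mathsf a$ is a constant $\asymp\cL^{-1/2}$ times $|x|^{-1/2}P_1F_w(x)$. The vectors $\mathsf b_j$ have the same shape, apart from the factor $X_{\ell'}$. Fix a non-zero smooth $h$ with $0\le h\le1$, supported in $[\frac12,1]$. Put
\[
A(x)=h(|x|/M)\,\mathsf a(x),\qquad B(y)=\sum_jh_j\Bigl(\log\frac M{|y|}\Bigr)\mathsf b_j(y).
\]
Lemma~\ref{PV} gives
\begin{equation}\label{norms}
\langle\mathsf a,A\rangle\asymp\cL^{-1},\qquad\|A\|^2\ll\cL^{-1},\qquad\|B\|^2\ll k\cL^{-1}.
\end{equation}

Take the inner product of \eqref{range} with $A$. In it, replace $h_j(\log(|x|/|y|))$ by $h_j(\log(M/|y|))$. Since $h_j'\ll\Lambda^{-3/2}$, partial summation and \eqref{dyadic} show that this costs $O(\eta\|A\|)$. The errors are $O(k\eta\cL^{-1/2})=o(\cL^{-1})$. Summing over $j$, we reach
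\begin{equation}\label{pairing}
\Re\,\Omega(A,B)\gg\frac k\cL,\qquad\text{where }\ \Omega(A,B)=\sum_{x,y}\frac{[x,y]}{\sqrt{|x|}}\langle B(y),A(x)\rangle .
\end{equation}
On the other hand, \eqref{wstates} gives
\begin{equation}\label{opb}
|\Omega(A',B')|\ll\sqrt k\,\|A'\|\,\|B'\|
\end{equation}
whenever $A'$ is supported on $|x|\asymp M$ and $B'$ on $|y|\le Me^{-L/2}$. So \eqref{pairing} survives changes of $A$ and $B$ that are small compared with the bounds in \eqref{norms}.

\subsection{Returning to integers}
Let $\ve$ be small, and take $z$ from Lemma~\ref{tight}. In the definitions of $\mathsf a$ and $\mathsf b_j$, insert $\Pi_z$ after $v$ or $v_j$, and after each of the two operators $\psi_1$ that follow. This changes each of them by $O(\ve)$ in norm.

The change is also $O(\ve\cL^{-1/2})$ on each dyadic range between $M^{0.8}$ and $M$. For the first two insertions, this follows from Lemma~\ref{PV} with $\Pi$ the identity. For the last one, Lemma~\ref{PV} shows that $\mathcal Q_{\rm Id}-\mathcal Q_{\Pi_z}$ governs the discarded mass in each of the $\asymp\cL$ dyadic ranges between $M^{0.7}$ and $M^{1.1}$. The total discarded mass is $O(\ve^2)$, so this difference is $O(\ve^2)$.

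By \eqref{opb}, we may fix $\ve$, and hence $z$, so that \eqref{pairing} still holds. From now on implied constants may depend on $z$. We select the best pair of patterns and absorb the signs in \eqref{pattern}. This gives vectors $A_1(m)$ and $B_1(n)$, indexed by odd squarefree integers with $M\ll m\le M$ and $Me^{-3L}\le n\le Me^{-L/2}$, such that
\[
\Re\sum_{m,n}\Bigl(\frac nm\Bigr)\langle B_1(n),A_1(m)\rangle\gg\frac{k\sqrt M}\cL .
\]
We apply Lemma~\ref{fourth} to $\mathsf a$ with the average over $\ell'$, and to $\mathsf b_j$ with the average over $\ell$. By convexity in the other prime, we get
\[
\sum_m\|A_1(m)\|^4\ll\frac M{(\cL M)^2},\qquad\sum_{n\sim Y}\|B_1(n)\|^4\ll\frac Y{(\Lambda\cL Y)^2}.
\]

\subsection{Truncation}
Let $C$ be large. Discard the $m$ for which $\|A_1(m)\|>C(\cL M)^{-1/2}\phi(m)/m$. There are $O(M/\sqrt C)$ of them, so they carry a squared norm $O(C^{-1/4}/\cL)$. Discard the $n$ for which $\|B_1(n)\|>C(\Lambda\cL n)^{-1/2}$. They carry a squared norm $O(C^{-2}k/\cL)$. By \eqref{opb}, the lower bound persists for a suitable fixed $C$.

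Finally, multiply $A_1(m)$ by $\sqrt{\cL M}/C$ and $B_1(n)$ by $\sqrt{\Lambda\cL n}/C$. The sum in Theorem~\ref{flat} is then
\[
\gg\frac{k\sqrt M}\cL\sqrt{\cL M}\sqrt{\Lambda\cL}=M\sqrt{kL}\asymp M\sqrt\cL .\qquad\qed
\]

\section{The lower bound in Theorem~\ref{main}}

By \eqref{known} we may assume that $R$ is large. Then $M$ is large and $\log N\asymp\cL$. Consider the integers $k=8^j$, with $j\ge1$, such that $k\le\cL^{1/100}$ and $L\ge4\log(M/N)$. Their number $J$ satisfies $J\asymp\log R$. The corresponding ranges of $n$ in Theorem~\ref{flat} are disjoint. They all lie below $Ne^{-L_*/4}$, where $L_*\gg\cL^{0.99}$ is the least value of $L$.

Let $A_j,B_j$ be the vectors given by Theorem~\ref{flat}. In the orthogonal sum of the Hilbert spaces, put $A=J^{-1/2}\bigoplus_jA_j$ and $B=\bigoplus_jB_j$. Then $\|A(m)\|\le\phi(m)/m$ and $\|B(n)\|\le1$, and
\begin{equation}\label{sumscales}
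\Re\sumf_m\sumf_n\frac{\langle B(n),A(m)\rangle}{\sqrt n}\Bigl(\frac nm\Bigr)\gg M\sqrt{\cL J}.
\end{equation}

Define vectors of norm at most $1$ by $a_m=A(m)m/\phi(m)$ and $b_{nt^2}=B(n)$, for $m,n$ odd and squarefree and $t$ odd with $nt^2\le N$. All other coefficients are zero. The sum over $t$ produces the factor
\[
\#\bigl\{t\le\sqrt{N/n}:(t,2m)=1\bigr\}=\frac{\phi(m)}{2m}\sqrt{\frac Nn}+\sum_{e\mid m}\mu(e)\,r(e,n),
\]
where $r(e,n)\ll\min(1,e^{-1}\sqrt{N/n})$. By \eqref{sumscales}, the first term contributes $\gg M\sqrt{N\cL J}$.

For the second term, we fix $e$ and a dyadic range $n\sim Y$, and apply \eqref{dyadic} in the variables $m/e$ and $n$. The contribution is
\[
\ll\sum_Y\sum_{e\le M}\sqrt{\frac Me}\sqrt{\frac Me+Y\cL}\,\sqrt Y\min\Bigl(1,\frac{\sqrt{N/Y}}e\Bigr)\ll\cL\,M\sqrt N\,e^{-L_*/8},
\]
which is negligible. Therefore
\[
\Bigl|\sum_{m\le M}\sum_{n\le N}\langle b_n,a_m\rangle\Bigl(\frac nm\Bigr)\Bigr|\gg M\sqrt{N\log N\log R}.
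\]
By Grothendieck's inequality \cite{Pis}, the left side is at most an absolute constant times $\cB(M,N)$, since all the vectors have norm at most $1$. This completes the proof of Theorem~\ref{main}. \qed

\end{document}
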